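\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Inference with Many Covariates and Heteroskedasticity\\ without Leverage Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Robust standard errors for regressions with many covariates are known to be consistent if all leverages stay below one half, or if they stay below one and the regression function is not too large. We show that asymptotically exact inference requires neither condition. The assumptions under which Cattaneo, Jansson and Newey (2018) prove asymptotic normality already suffice. Our procedure is root-$n$ consistent and invariant to the nuisance coefficients. It uses OLS when an observable diagnostic is small and adjusts the OLS weights otherwise. Some adjustment is needed: we give a design in which no estimator of the OLS variance is consistent, and which shows that both known conditions are sharp. If the covariates approximate the conditional mean of the regressor of interest, OLS can always be retained. Under independent sampling and a rate condition on the approximation errors, it is then enough that the residual degrees of freedom $\nu$ diverge, however slowly. A ridge variance estimator converges at the rate $\nu^{-1/3}$ in every such design, and this rate is minimax optimal.
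\end{abstract}

\noindent\textit{Keywords:} many regressors, heteroskedasticity, leverage, standard errors, minimax rates.

\section{Introduction}

Regressions used to measure the effect of a treatment often contain so many controls that some observations are fitted almost perfectly. Specifications with several sets of fixed effects are a familiar example. The coefficient of interest may still be estimated precisely, but the residuals are then poor proxies for the errors, and it is unclear whether that precision can be assessed without assuming homoskedasticity.

We study this question in the model
\begin{equation}\label{model}
y_i=\beta'x_i+\gamma_n'w_i+u_i,\qquad i=1,\dots,n,
\end{equation}
where $x_i$ has fixed dimension $d$ and the dimension $K_n$ of $w_i$ may be comparable to $n$. Cattaneo, Jansson and Newey (2018, hereafter CJN) show that the OLS estimator of $\beta$ is asymptotically normal when $\limsup K_n/n<1$. Their main result, Theorem 4, supplies a consistent variance estimator under the further condition that the largest leverage of the covariates is bounded away from $1/2$ from below. This forces $K_n<n/2$, and a single observation can violate it.

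The leading alternative is the leave-out estimator of Kline, Saggio and S{\o}lvsten (2020), which Jochmans (2022) analyzes in the framework of CJN. It allows leverages that are bounded away from one. In exchange it depends on $\gamma_n$, and its consistency is proved under a growth restriction on the regression function and stronger conditions on the approximation errors. Jochmans observes that invariance to the regression coefficients seems hard to achieve once $K_n/n$ exceeds $1/2$.

We obtain three sets of results. First, the CJN estimator, computed with a generalized inverse, is consistent whenever the covariates approximate the conditional mean of $x_i$ in mean square. No restriction is placed on leverage, on the rank or conditioning of the system being solved, or on $\gamma_n$. Second, without that approximation property the OLS variance cannot in general be estimated consistently by any method. Nevertheless, a modification of the OLS weights gives asymptotically exact root-$n$ inference under the assumptions of CJN's normality theorem alone. This is our main result, Theorem \ref{thm:main}. Third, we allow $K_n/n\to1$ at any speed compatible with $n-K_n\to\infty$, and find the optimal rate for estimating the OLS variance in that setting.

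The variance estimators we use descend from Hartley, Rao and Kiefer (1969) and Rao (1970), and the threshold $1/2$ goes back to Horn and Horn (1975). Dobriban, Su, Yang and Zhang (2018) prove that the relevant linear system is generically nonsingular if $(n-K_n)(n-K_n+1)/2\ge n$, and bound its condition number for random designs with $\limsup K_n/n<1/2$. D'Adamo (2019) extends the CJN estimator to clustered errors, assuming that a similar system has a bounded inverse. Anatolyev and Ng (2026) and Koles\'ar, Min, Wang and Zhang (2026) develop leave-cluster-out methods, which need nonsingular diagonal blocks of the annihilator matrix. Our proofs rely on the randomness of $x_i$, a resource also exploited, for a different purpose, by Zhang, Ding, Zhou and Wang (2024).

The closest recent work is Chen (2026a), who treats variance estimation as a linear inverse problem, proposes an estimator that does not require invertibility, and develops asymptotic theory for it that allows growing clusters. Chen (2026b) studies the associated identification problem. We therefore claim no novelty for dispensing with the inverse. Chen's estimator is built from the annihilator of $x_i$ and $w_i$ jointly, whereas our argument depends on using a space determined by $w_i$ alone. We have not compared Chen's regularity conditions with those of our Theorem \ref{thm:ols} item by item. However, Theorem \ref{thm:neg} shows that every consistency theorem for the OLS variance must assume something beyond the conditions of Theorem \ref{thm:main}.

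Section \ref{sec:overview} describes the estimators and the idea behind the results. Section \ref{sec:setup} states and discusses the assumptions. Section \ref{sec:results} presents the theorems, and Section \ref{sec:concl} concludes. All proofs are in the appendix.

\section{Overview of Results}\label{sec:overview}

Stack (\ref{model}) as $y=X\beta+W\gamma_n+u$. Let $M$ be the orthogonal projection onto the orthogonal complement of the columns of $W$, so that $1-M_{ii}$ is the leverage of observation $i$, and let $\hat V=MX$. We write $\langle A,B\rangle=\tr(A'B)$, $\|\cdot\|_F$ for the associated norm, $\|\cdot\|$ for the Euclidean or operator norm, and $\odot$ for the entrywise product. For a vector $a$, we abbreviate $a\odot a$ to $a^2$.

The observations come in independent groups of bounded size, which may be singletons. Define
\[
\cL=\{MEM:\ E=E',\ E_{ij}=0\text{ unless $i$ and $j$ belong to the same group}\}.
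\]
This space contains every covariance matrix that the projected errors can have. Let $\cP$ be the orthogonal projection of $\mathbb R^{n\times n}$ onto $\cL$, and let $B_1,\dots,B_m$ be an orthonormal basis of $\cL$ that depends only on $W$ and the groups. Note that $m=O(n)$.

For an $n\times d$ matrix of weights $Z=MZ$ with columns $z_1,\dots,z_d$, set
\[
\hat\beta(Z)=(Z'X)^{-1}Z'y,\qquad \hat u=M(y-X\hat\beta(Z)),\qquad
\hat\Sigma(Z)=\frac1nZ'\cP(\hat u\hat u')Z .
\]
OLS corresponds to $Z=\hat V$. For the weights we use, $\Gamma(Z)=Z'X/n$ is symmetric. Our goal is
\begin{equation}\label{goal}
\hat\Omega(Z)^{-1/2}\sqrt n\,(\hat\beta(Z)-\beta)\to_d\mathcal N(0,I),\qquad
\hat\Omega(Z)=\Gamma(Z)^{-1}\hat\Sigma(Z)\Gamma(Z)^{-1}.
\end{equation}
When the groups are singletons, put $G=M\odot M$, with Moore--Penrose inverse $G^+$, and let $\hat v_i'$ be the $i$th row of $\hat V$. Then
\[
\hat\Sigma(\hat V)=\frac1n\sum_{i=1}^n\sum_{j=1}^n(G^+)_{ij}\,\hat v_i\hat v_i'\,\hat u_j^2 ,
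\]
which is the CJN estimator whenever $G$ is invertible. All of these variance estimators are unchanged if a linear combination of the columns of $X$ and $W$ is added to $y$.

CJN control their estimator through a bound on $G^{-1}$, and this is where the leverage condition enters. We work instead with the observable quantity
\[
\Delta(Z)^2=\sum_{a,b=1}^d\|\cP(z_az_b')\|_F^2=\sum_{k=1}^m\|Z'B_kZ\|_F^2 .
\]
Entry $(a,b)$ of $n\hat\Sigma(Z)$ is a quadratic form in $\hat u$ with matrix $\cP(z_az_b')$. Its noise is therefore of order $\Delta(Z)$, and consistency calls for $\Delta(Z)=o_p(n)$.

To see why this can hold in arbitrary designs, let $d=1$ and suppose $x_i$ is linear in $w_i$ up to independent noise. The matrix $\hat V\hat V'$ has norm of order $n$. But each of its $m=O(n)$ coordinates $\hat V'B_k\hat V$ has bounded variance, and their means have a sum of squares of order at most $n$. Hence $\Delta(\hat V)=O_p(\sqrt n)$. The eigenvalues of $G$ play no part in this calculation.

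If $\hat V$ also has a systematic component, that component may have a large projection on $\cL$. We then replace $\hat V$ by nearby weights for which $\Delta$ is small. The work lies in showing that this step preserves the idiosyncratic variation in $x_i$ and does not amplify misspecification bias.

\section{Setup}\label{sec:setup}

\subsection{Framework}

Let $\cW$ be a $\sigma$-field with respect to which $W$ is measurable, and let $\cF$ be generated by $\cW$ and $X$. Dependence on $n$ is mostly suppressed. Define
\begin{gather*}
V=X-\E[X|\cW],\qquad \tilde V=MV,\qquad \tilde Q=M\,\E[X|\cW],\\
U=y-\E[y|\cF],\qquad \Psi=\E[UU'|\cF],\qquad R=\E[u|\cF],\qquad r=\E[u|\cW].
\end{gather*}
Thus $\hat V=\tilde V+\tilde Q$ and $u=U+R$. The target of $\hat\Sigma(Z)$ is $\Sigma(Z)=Z'\Psi Z/n$, and we write $\Omega(Z)=\Gamma(Z)^{-1}\Sigma(Z)\Gamma(Z)^{-1}$. The approximation errors are measured by
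\[
\chi_n=\E\|\tilde Q\|_F^2/n,\qquad \varrho_n=\E\|R\|^2/n,\qquad \rho_n=\E\|r\|^2/n .
\]
With $V_i'$ denoting the $i$th row of $V$, let
\[
\mathcal C_n=\max_i\big\{\E[U_i^4|\cF]+\E[\|V_i\|^4|\cW]\big\}+\frac1{\lambda_{\min}(\Psi)}+\frac1{\lambda_{\min}(\E[\tilde V'\tilde V|\cW]/n)} .
\]

\begin{assumption}[Sampling]\label{a1}
The sample is partitioned into known groups whose maximal size is $O(1)$. Given $\cW$, the collections $\{(U_i,V_i):i\text{ in group }g\}$ are independent across $g$.
\end{assumption}

\begin{assumption}[Design]\label{a2}
$W$ has full column rank with probability approaching one, $\limsup K_n/n<1$, and $\mathcal C_n=O_p(1)$.
\end{assumption}

\begin{assumption}[Approximations]\label{a3}
$\chi_n=O(1)$ and $\varrho_n+n(\varrho_n-\rho_n)+n\chi_n\varrho_n=o(1)$.
\end{assumption}

\subsection{Discussion of Assumptions}

Apart from our taking the groups to be known, as they are in CJN's examples, these conditions are implied by CJN's Assumptions 1--3. They are weaker in three respects. Errors may be correlated within groups. Our $\chi_n$ is no larger than theirs, which is defined through a population projection. Finally, we omit their negligibility condition
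\begin{equation}\label{neg}
\max_i\|\hat v_i\|=o_p(\sqrt n).
\end{equation}

It is useful to record what earlier results add to CJN's Assumptions 1--3. With $\mathcal M_n=1-\min_iM_{ii}$, CJN's Theorem 4 adds
\begin{equation}\label{cjn}
\mathbb P[\mathcal M_n<1/2]\to1,\qquad 1/(1/2-\mathcal M_n)=O_p(1).
\end{equation}
Theorem 1 of Jochmans (2022) adds, with $\tilde Q_i'$ the rows of $\tilde Q$,
\begin{equation}\label{joch}
\frac1{1-\mathcal M_n}=O_p(1),\quad n\varrho_n=O(1),\quad \frac1n\sum_i\|\tilde Q_i\|^4=O_p(1),\quad \max_i|\E[y_i|\cF]|=o_p(\sqrt n).
\end{equation}
Our main theorem uses none of (\ref{neg})--(\ref{joch}).

\subsection{Motivating Examples}

The condition $\chi_n\to0$ separates the cases in which we can always retain OLS from those in which we may not. It holds in common versions of the three models that motivate CJN.

\paragraph{Increasing dimension.} If the data are i.i.d.\ and $\E[x_i|w_i]$ is linear, then $\chi_n=0$. This includes saturated specifications, and randomized treatments when there is an intercept. The distribution of $w_i$ is otherwise unrestricted.

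\paragraph{Fixed effects.} If $\E[x_i|\cW]$ is additive in the included fixed effects, then again $\chi_n=0$. There may be any number of sets of effects, the effects may be arbitrarily large, and no further condition on the matching network is needed.

\paragraph{Partially linear model.} If $w_i$ consists of series terms that approximate the conditional mean of $x_i$ in mean square, then $\chi_n\to0$. The leverages generated by the basis, which are often hard to bound, need not be examined.

\section{Results}\label{sec:results}

\subsection{Variance Estimation for OLS}

We begin with conditions under which the point estimator can be left as it is.

\begin{theorem}\label{thm:ols}
Let Assumptions \ref{a1}--\ref{a3} hold.
\begin{enumerate}
\item[(a)] If $\Delta(\hat V)=o_p(n)$, then $\hat\Sigma(\hat V)=\Sigma(\hat V)+o_p(1)$ and (\ref{goal}) holds with $Z=\hat V$.
\item[(b)] $\Delta(\hat V)/n=O_p(n^{-1/2}+\chi_n^{1/2})$. In particular, (a) applies whenever $\chi_n\to0$.
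\item[(c)] If the groups are singletons and (\ref{neg}) and (\ref{cjn}) hold, then (a) applies.
\end{enumerate}
\end{theorem}

Part (b) gives an invariant and consistent variance estimator over the whole range $\limsup K_n/n<1$, even if $G$ is singular and leverages approach one. Part (c) shows that, under independent sampling, CJN's Theorem 4 is a special case of (a).

\begin{remark}
The ratio $\Delta(\hat V)/\|\hat V\|_F^2$ lies in $[0,1]$ and does not involve $y$. For $d=1$ and homoskedastic Gaussian errors, it is $2^{-1/2}$ times the coefficient of variation of the leading term of $\hat\Sigma(\hat V)$. Its inverse square is thus a Satterthwaite degrees of freedom, of the kind used by Bell and McCaffrey (2002) and Dobriban et al.\ (2018).
\end{remark}

One might hope to remove the hypothesis of part (a) by using a better variance estimator. The next result rules this out, whether or not the estimator is invariant.

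\begin{theorem}\label{thm:neg}
For each even $n\ge4$ there are a nonrandom $W$, with all leverages equal to $1/2-1/n$, and a family $\mathfrak P_n$ of Gaussian models with $d=1$ and independent observations, such that:
\begin{enumerate}
\item[(a)] along every sequence from $\mathfrak P_n$, Assumptions \ref{a1}--\ref{a3} and (\ref{neg}) hold, $\varrho_n=0$, $\max_i|\tilde Q_i|=1$, and $\max_i|\E[y_i|\cF]|\le\sqrt{2n}$;
\item[(b)] every estimator $\tilde\Sigma_n=\tilde\Sigma_n(y,X,W)$ satisfies
\[
\liminf_{n}\ \sup_{P\in\mathfrak P_n}P\big[|\tilde\Sigma_n-\Sigma(\hat V)|>1/10\big]\ge1/5 .
\]
\end{enumerate}
\end{theorem}

This design satisfies the first condition in (\ref{cjn}) and fails only the second. It also satisfies (\ref{joch}), except that the last $o_p(\sqrt n)$ is replaced by $O(\sqrt n)$. Both earlier theorems are therefore sharp as statements about OLS with $\chi_n=O(1)$. In particular, $G$ is invertible here, so invertibility alone does not deliver consistency.

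\subsection{Inference without Additional Assumptions}

Theorem \ref{thm:neg} concerns one estimator of $\beta$. It leaves open the use of another whose variance is easier to learn. We construct such an estimator from $(X,W)$ in two steps.

First, let $T=\sum_kB_k^2$. This matrix does not depend on the choice of basis, and it equals $M(G^+\odot M)M$ for singleton groups. Let $\Pi_*$ be $M$ minus the orthogonal projection onto the eigenvectors of $T$ with eigenvalues above $\sqrt n$. Because $\tr T=m$, only $O(\sqrt n)$ directions are removed.

Second, fix a sequence with
\[
\varepsilon_n\to0,\qquad n^{1/8}\varepsilon_n\to\infty,
\]
and put $\tau_n=\varepsilon_n\|\hat V\|_F^2$. If $\Delta(\hat V)\le\tau_n$, set $Z_*=\hat V$. Otherwise consider the program
\begin{equation}\label{prog}
\min_Z\ \|Z-\hat V\|_F^2\quad\text{subject to}\quad Z=\Pi_*Z,\quad\Delta(Z)\le\tau_n ,
\end{equation}
and let $Z_*$ be any of its Karush--Kuhn--Tucker points, chosen as a measurable function of $(X,W)$. Explicitly, $Z_*$ is feasible and, for some $\mu\ge0$, solves
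\begin{equation}\label{kkt}
Z+\mu\,\Pi_*\cD(Z)=\Pi_*\hat V,\qquad \mu\,(\Delta(Z)-\tau_n)=0,\qquad \cD(Z)=\sum_kB_kZZ'B_kZ .
\end{equation}
The program has a minimizer because its feasible set is closed and contains zero. The gradient of $\Delta^2$ is $4\cD$, and $\langle Z,\cD(Z)\rangle=\Delta(Z)^2$ is positive when the constraint binds. Hence every local minimizer satisfies (\ref{kkt}). Although (\ref{prog}) is not convex, a global solution is not needed.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{a1}--\ref{a3} hold.
\begin{enumerate}
\item[(a)] $\hat\Sigma(Z_*)=\Sigma(Z_*)+o_p(1)$, and (\ref{goal}) holds with $Z=Z_*$.
\item[(b)] $\Omega(Z_*)\preceq\|\Psi\|\,(\tilde V'\tilde V/n)^{-1}+o_p(1)$. In particular, $\hat\Omega(Z_*)=O_p(1)$.
\item[(c)] If $\chi_n\to0$, then $\sqrt n\,(\hat\beta(Z_*)-\hat\beta(\hat V))=o_p(1)$.
\end{enumerate}
\end{theorem}

The resulting confidence intervals have asymptotically exact coverage and length $O_p(n^{-1/2})$, whatever the leverages and whatever $\gamma_n$. Part (b) limits the cost of reweighting. Under homoskedasticity, $\hat\beta(Z_*)$ is asymptotically at least as precise as the infeasible estimator $\hat\beta(\tilde V)$, which first removes the true conditional mean from $X$. By part (c), there is no first-order cost when $\chi_n\to0$. When $\chi_n\not\to0$ and (\ref{cjn}) or (\ref{joch}) is known to hold, OLS with the earlier standard errors remains available and may be more precise.

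\begin{remark}\label{rem:diag}
If the errors are uncorrelated within groups, one may wish to define $\cL$ using diagonal $E$ only, which does not require knowing the groups. Theorems \ref{thm:ols} and \ref{thm:main} remain true for this choice provided $\sqrt n\varrho_n\to0$. The one step affected is identified in the proof of Lemma \ref{lem:master}.
\end{remark}

\subsection{Few Residual Degrees of Freedom}

We now drop the requirement $\limsup K_n/n<1$. Write $\nu=n-K_n$. If $\nu^2$ is small relative to $n$, then $\cL$ may contain every symmetric matrix on the range of $M$, and projecting on it removes no noise. Regularization solves this problem.

\begin{assumption}\label{a4}
Assumption \ref{a1} holds with singleton groups, $W$ has full column rank, and $\nu\to\infty$. With $n$ replaced by $\nu$ in its last term, $\mathcal C_n=O_p(1)$. Moreover, $\|MR\|=o_p(1)$ and $\|\tilde Q\|_F^2=O_p(\nu^{1/3})$.
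\end{assumption}

The last two conditions hold trivially if the conditional means of $y_i$ and $x_i$ are linear. Observations with $M_{ii}=0$ contribute to neither $\hat V$ nor $\hat u$, and we discard them. With $D=\diag(M_{11},\dots,M_{nn})$ and OLS residuals $\hat u$, define
\[
\hat\Sigma^{\mathtt R}=\frac1\nu\sum_{i,j}\kappa_{ij}\,\hat v_i\hat v_i'\,\hat u_j^2,\qquad
\kappa=(G+\lambda D)^{-1},\qquad\lambda=\nu^{-1/3}.
\]
The target is now $\Sigma_\nu=\hat V'\Psi\hat V/\nu$, and we put $\Gamma_\nu=\hat V'\hat V/\nu$.

\begin{theorem}\label{thm:ridge}
Under Assumption \ref{a4}, $\hat\Sigma^{\mathtt R}=\Sigma_\nu+O_p(\nu^{-1/3})$ and
\[
(\Gamma_\nu^{-1}\hat\Sigma^{\mathtt R}\Gamma_\nu^{-1})^{-1/2}\sqrt\nu\,(\hat\beta(\hat V)-\beta)\to_d\mathcal N(0,I).
\]
\end{theorem}

The theorem covers, for example, $K_n=n-\lfloor\log n\rfloor$, for which $G$ is singular in every design once $n$ is large. The error variances may depend on $x_i$. The rate reflects a bias of order $\lambda$ and a standard deviation of order $(\lambda\nu)^{-1/2}$. No estimator improves on it uniformly over designs.

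\begin{theorem}\label{thm:rate}
There is a constant $c>0$ with the following property. For each integer $b\ge2$ there are a nonrandom $W$, with $n=2b^4$ and $\nu=2b^3$, and a family $\mathfrak P_n$ of Gaussian models with $d=1$, $R=\tilde Q=0$, and all variances of $U_i$ and $V_i$ in $[1/2,3/2]$, such that Assumption \ref{a4} holds and every estimator $\tilde\Sigma_n$ satisfies
\[
\liminf_{b\to\infty}\ \sup_{P\in\mathfrak P_n}P\big[|\tilde\Sigma_n-\Sigma_\nu|>\nu^{-1/3}/10\big]\ge c .
\]
\end{theorem}

\section{Conclusion}\label{sec:concl}

High leverage does not prevent asymptotically exact inference on a fixed number of coefficients under heteroskedasticity. Idiosyncratic variation in the regressor of interest yields an estimable variance in every design we consider. The obstruction at leverage one half comes from systematic variation that the covariates fail to absorb, and changing the weights removes it.

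Our results are asymptotic, and we have not studied finite-sample performance or the practical choice of $\varepsilon_n$. Like their predecessors, the variance estimators need not be positive definite in finite samples. Extensions to groups of growing size, and of Theorem \ref{thm:ridge} to grouped data, are left open.

\appendix
\section{Proofs}

We write $a_n\lesssim b_n$ if $a_n\le O_p(1)\,b_n$, with the $O_p(1)$ factor common to all indices involved. Bounds on conditional moments are converted to stochastic orders by the conditional Markov inequality. Under Assumption \ref{a1}, the group subvectors of $U$ are independent and centered given $\cF$.

\subsection{Preliminary Lemmas}

\begin{lemma}\label{lem:qf}
Let $\xi,\zeta\in\mathbb R^n$ be centered, with fourth moments of all entries at most $c$. Suppose the pairs of subvectors $(\xi_g,\zeta_g)$ are independent across groups of size at most $s$. Then $\|\E\xi\zeta'\|\le s\sqrt c$, and $\Var(\xi'A\zeta)\le C_sc\|A\|_F^2$ for every nonrandom $A$, where $C_s$ depends only on $s$.
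\end{lemma}

\begin{proof}
The matrix $\E\xi\zeta'$ is block diagonal with entries bounded by $\sqrt c$. In $\xi'A\zeta=\sum_{g,h}\xi_g'A_{gh}\zeta_h$, the terms indexed by $(g,h)$ and $(g',h')$ are uncorrelated unless $\{g,h\}=\{g',h'\}$. Each term has second moment at most $s^2c\|A_{gh}\|_F^2$.
\end{proof}

We apply the lemma to $U$ given $\cF$, and to the columns $V_{\cdot a}$ of $V$ given $\cW$. In particular, $\|\Psi\|\lesssim1$, and $C_{ab}=\E[V_{\cdot a}V_{\cdot b}'|\cW]$ satisfies $\|C_{ab}\|\lesssim1$ and $\|C_{ab}\|_F\lesssim\sqrt n$. Since $\rho_n\le\varrho_n$ and $\E\|R-r\|^2=n(\varrho_n-\rho_n)$, Assumption \ref{a3} gives
\begin{equation}\label{approx}
\|\tilde Q\|_F=O_p(\sqrt n),\qquad(1+\|\tilde Q\|_F)\|r\|=o_p(\sqrt n),\qquad\|R-r\|=o_p(1).
\end{equation}

\begin{lemma}\label{lem:proj}
Let Assumptions \ref{a1}--\ref{a3} hold. Let $\Pi$ be either $M$ or $\Pi_*$, and let $\Xi=\Pi V$ have columns $\xi_a$.
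\begin{enumerate}
\item[(a)] $\Xi'\Xi=\E[\tilde V'\tilde V|\cW]+O_p(\sqrt n)$, $\Xi'\tilde Q=O_p(\sqrt n)$, and $\|\tilde V-\Xi\|_F=O_p(n^{1/4})$.
\item[(b)] $\Delta(\Xi+H)\lesssim\sqrt n\,(1+\|\tilde Q\|_F)$, uniformly over $\|H\|_F\le\|\tilde Q\|_F$.
\item[(c)] If $\Pi=\Pi_*$, then $\sum_k\|\Xi'B_kZ\|_F^2\lesssim n^{3/4}\|Z\|_F^2$, uniformly over $Z=\Pi Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
All moments are conditional on $\cW$.

(a) The variable $\xi_a'\xi_b$ has mean $\langle\Pi,C_{ab}\rangle$ and variance $\lesssim n$. The matrix $M-\Pi$ is a projection of rank $O(\sqrt n)$, so $|\langle M-\Pi,C_{ab}\rangle|\lesssim\sqrt n$. This gives the first and third claims. The entries of $\Xi'\tilde Q$ are centered with variance $\lesssim\|\tilde Q\|_F^2$.

(b) By Lemma \ref{lem:qf} and Bessel's inequality,
\[
\sum_k\E(\xi_a'B_k\xi_b)^2=\sum_k\langle B_k,\Pi C_{ab}\Pi\rangle^2+\sum_k\Var(\xi_a'B_k\xi_b)\lesssim\|C_{ab}\|_F^2+m\lesssim n .
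\]
Hence $\Delta(\Xi)\lesssim\sqrt n$. Since $\cP$ is a contraction,
$\Delta(\Xi+H)\le\Delta(\Xi)+2\|\Xi\|_F\|H\|_F+\|H\|_F^2$. Now use (a) and (\ref{approx}).

(c) Put $\tilde B_k=\Pi B_k\Pi$ and $\tilde T=\sum_k\tilde B_k^2$. Then $\tilde T\preceq\Pi T\Pi\preceq\sqrt n\,I$ and $\tr\tilde T\le m$, so $\tr\tilde T^2\le m\sqrt n$. For $z=\Pi z$,
\[
\sum_k(\xi_a'B_kz)^2=z'Fz,\qquad F=\sum_k\tilde B_kV_{\cdot a}V_{\cdot a}'\tilde B_k,\qquad
\|F\|_F^2=\sum_{k,l}(V_{\cdot a}'\tilde B_k\tilde B_lV_{\cdot a})^2 .
\]
The quadratic form indexed by $(k,l)$ has mean $\langle B_k,\Pi\tilde B_lC_{aa}\Pi\rangle$. By Bessel's inequality, the squares of these means sum to at most $\sum_l\|\tilde B_lC_{aa}\|_F^2\lesssim m$. The variances sum to $\lesssim\sum_{k,l}\|\tilde B_k\tilde B_l\|_F^2=\tr\tilde T^2$. Thus $\|F\|\le\|F\|_F\lesssim n^{3/4}$.
\end{proof}

In the next lemma, the choice between $M$ and $\Pi_*$ may depend on $X$. A stochastic bound that has been proved for each of the two choices also holds for the selected one.

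\begin{lemma}\label{lem:master}
Let Assumptions \ref{a1}--\ref{a3} hold. Let $\Pi\in\{M,\Pi_*\}$ and $Z=\Pi Z$ be $\cF$-measurable, and suppose that
\begin{enumerate}
\item[(i)] $\|Z-\Pi V\|_F\le\|\tilde Q\|_F$ with probability approaching one;
\item[(ii)] $\Delta(Z)=o_p(n)$;
\item[(iii)] $Z'X$ is symmetric, and $Z'X\succeq Z'Z\succeq\tilde V'\tilde V+o_p(n)$;
\item[(iv)] $1\{\Pi\ne M\}\,\|r\|^2=o_p(\sqrt n)$.
\end{enumerate}
Then $Z'R=o_p(\sqrt n)$, $\hat\Sigma(Z)=\Sigma(Z)+o_p(1)$, and (\ref{goal}) holds.
\end{lemma}

\begin{proof}
Write $Z=\Xi+H$ with $\Xi=\Pi V$, and let $h_a$ be the columns of $H$. By (i) and Lemma \ref{lem:proj}(a), $\|Z\|_F$ and $\|\hat V\|_F$ are $O_p(\sqrt n)$. Together with (iii), Assumption \ref{a2} and $Z'X=Z'\hat V$, this shows that $\Gamma(Z)$, $\Sigma(Z)$, $\Omega(Z)$ and their inverses are $O_p(1)$.

\emph{Step 1: normality.} Since $r$ is $\cW$-measurable, $\Xi'r=O_p(\|r\|)$. By (\ref{approx}),
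\[
Z'R=Z'(R-r)+\Xi'r+H'r=o_p(\sqrt n).
\]
Therefore $\sqrt n(\hat\beta(Z)-\beta)=\Gamma(Z)^{-1}Z'U/\sqrt n+o_p(1)$. Because $M\diag(z_a^2)M\in\cL$,
\[
\|z_a^2\|^2=\langle M\diag(z_a^2)M,\cP(z_az_a')\rangle\le\|z_a^2\|\,\Delta(Z).
\]
So the sum of the fourth powers of the entries of $Z$ is $o_p(n^2)$. Given $\cF$, any fixed unit-norm linear combination of $\Omega(Z)^{-1/2}\Gamma(Z)^{-1}Z'U/\sqrt n$ is a sum of independent centered group contributions. It has variance one, and the fourth moments of the contributions sum to $o_p(1)$. Lyapunov's theorem gives $\Omega(Z)^{-1/2}\sqrt n(\hat\beta(Z)-\beta)\to_d\mathcal N(0,I)$.

\emph{Step 2: the leading term of $\hat\Sigma(Z)$.} Fix $a,b$ and put $A=\cP(z_az_b')$, so that $A=A'=MAM$ and $\|A\|_F=o_p(n)$. Then
\[
n\hat\Sigma_{ab}(Z)=\hat u'A\hat u=(U+r+e)'A(U+r+e),\qquad e=(R-r)-\hat V(\hat\beta(Z)-\beta),
\]
and $\|e\|=O_p(1)$. Since $M\Psi M\in\cL$, we have $\E[U'AU|\cF]=\langle A,M\Psi M\rangle=z_a'\Psi z_b$. Lemma \ref{lem:qf} then gives $U'AU=n\Sigma_{ab}(Z)+o_p(n)$.

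\emph{Step 3: remainders other than $r'Ar$.} Clearly $e'Ae=O_p(\|A\|_F)$. Conditioning on $\cF$ shows that $(R-r)'AU=O_p(\|A\|_F)$ and $\hat V'AU=O_p(\sqrt n\|A\|_F)$. Hence $e'AU=O_p(\|A\|_F)$. Both $r'AU$ and $r'Ae$ are $O_p(\|Ar\|)$, and by Lemma \ref{lem:proj}(b) and (\ref{approx}),
\[
\|Ar\|\le\Delta(Z)\|r\|\lesssim\sqrt n(1+\|\tilde Q\|_F)\|r\|=o_p(n).
\]

\emph{Step 4: the term $r'Ar$.} We have $r'Ar=z_a'Bz_b$, where $B=\cP(rr')$ is $\cW$-measurable and $\|B\|_F\le\|r\|^2$. Conditioning on $\cW$ gives $\|B\xi_a\|\lesssim\|B\|_F$. By (i) and (\ref{approx}),
\[
|h_a'B\xi_b|+|\xi_a'Bh_b|+|h_a'Bh_b|\lesssim\|\tilde Q\|_F\|r\|^2+\|\tilde Q\|_F^2\|r\|^2=o_p(n).
\]
By Lemma \ref{lem:qf}, $\xi_a'B\xi_b=\langle B,\Pi C_{ab}\Pi\rangle+O_p(\|r\|^2)$. If $\Pi\neq M$, the inner product is $O_p(\sqrt n\|r\|^2)$, which is $o_p(n)$ by (iv). If $\Pi=M$, the symmetric part of $MC_{ab}M$ belongs to $\cL$. The inner product then equals $r'MC_{ab}Mr=O_p(\|r\|^2)=o_p(n)$.

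This last step is the only one that needs $\cL$ to accommodate the covariances of $V$. In the setting of Remark \ref{rem:diag}, the bound $O_p(\sqrt n\|r\|^2)$ suffices for $\Pi=M$ as well.

Steps 2--4 show that $\hat\Sigma(Z)=\Sigma(Z)+o_p(1)$. With Step 1, this proves (\ref{goal}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:ols}}

For (a), apply Lemma \ref{lem:master} with $\Pi=M$ and $Z=\hat V$. Conditions (i) and (iv) are trivial, and (ii) is assumed. Condition (iii) follows from
\begin{equation}\label{gram}
\hat V'X=\hat V'\hat V=\tilde V'\tilde V+\tilde Q'\tilde Q+O_p(\sqrt n).
\end{equation}
Part (b) is Lemma \ref{lem:proj}(b) with $H=\tilde Q$. For (c), note that $\sum_jM_{ij}^2=M_{ii}$. When $\mathcal M_n<1/2$, Gershgorin's theorem therefore gives
$\lambda_{\min}(G)\ge\min_iM_{ii}(2M_{ii}-1)\ge1/2-\mathcal M_n$. Consequently,
\[
\Delta(\hat V)^2=\sum_{a,b}(\hat V_{\cdot a}\odot\hat V_{\cdot b})'G^{-1}(\hat V_{\cdot a}\odot\hat V_{\cdot b})\le\frac{\sum_i\|\hat v_i\|^4}{1/2-\mathcal M_n}=o_p(n^2).\qquad\qed
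\]

\subsection{Proof of Theorem \ref{thm:neg}}

Let $n=2N$, and index observations by $(t,i)$ with $t\in\{1,2\}$ and $i\le N$. Let the columns of $W$ be a basis for the vectors whose entry $(t,i)$ is $\alpha_i$, where $\sum_i\alpha_i=0$. The range of $M$ is spanned by the within-pair contrasts and the constant vector, so every diagonal entry of $M$ equals $1/2+1/n$. Let
\[
x_{ti}=1\{t=1\}+V_{ti},\qquad y_{ti}=\alpha_i+U_{ti},
\]
with independent $V_{ti}\sim\mathcal N(0,1)$, $U_{1i}\sim\mathcal N(0,1+\theta)$ and $U_{2i}\sim\mathcal N(0,1-\theta)$. The family $\mathfrak P_n$ consists of these models with $\theta=\pm1/4$ and $\max_i|\alpha_i|\le2\sqrt N$.

Here $\tilde Q_{ti}=1\{t=1\}$. With $\bar x\to_p1/2$ denoting the overall mean, $\hat v_{1i}$ and $\hat v_{2i}$ equal $\bar x\pm(x_{1i}-x_{2i})/2$. Part (a) follows. Moreover, $N^{-1}\sum_i\hat v_{1i}^2\to_p3/2$ and $N^{-1}\sum_i\hat v_{2i}^2\to_p1/2$, so that
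\[
\Sigma(\hat V)\to_p1+\theta/2=1\pm1/8,\quad\text{uniformly in }\alpha .
\]

We use Le Cam's method (see Tsybakov, 2009, Chapter 2). Let $J$ be the $N\times N$ centering matrix. Draw $\alpha=\sqrt NJ\zeta$, where the $\zeta_i$ are i.i.d.\ with density $f(s)=\cos^2(\pi s/2)$ on $[-1,1]$. The regressor is independent of $y$, and its law does not involve $\theta$. Put $y_i^\pm=y_{1i}\pm y_{2i}$. Then $y^-\sim\mathcal N(0,2I)$ and
\[
y^+=2\alpha+\theta y^-+e,\qquad e\sim\mathcal N(0,\tfrac{15}8I),
\]
with $y^-$, $e$ and $\zeta$ independent. Given $y^-$, the vector $y^+$ is equivalent to the two independent components
\[
\bar y^+=\theta\bar y^-+\bar e,\qquad Jy^+=J(2\sqrt N\zeta+\theta y^-)+Je .
\]

We bound the Hellinger affinity between $\theta=1/4$ and $\theta=-1/4$, given $y^-$. For the first component it equals $\exp(-N(\bar y^-)^2/60)$. For the second, data processing bounds it below by the affinity between $\zeta$ and $\zeta+y^-/(4\sqrt N)$. Since $\int((\sqrt f)')^2=\pi^2/4$, the affinity between $f$ and its shift by $s$ is at least $1-\pi^2s^2/8$. Multiplying over components and averaging over $y^-$, the affinity between the two mixtures is at least
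\[
1-\E\frac{N(\bar y^-)^2}{60}-\E\frac{\pi^2\|y^-\|^2}{128N}=1-\frac1{30}-\frac{\pi^2}{64}>0.81 .
\]
Their total variation distance is thus at most $(1-0.81^2)^{1/2}<0.6$. Hence the two error probabilities of the test that selects $\theta=1/4$ when $\tilde\Sigma_n>1$ sum to more than $0.4$. Outside an event of probability $o(1)$, an error implies $|\tilde\Sigma_n-\Sigma(\hat V)|>1/10$. This proves (b). \qed

\subsection{Proof of Theorem \ref{thm:main}}

We verify the hypotheses of Lemma \ref{lem:master}, taking $\Pi=M$ on the event $\{\Delta(\hat V)\le\tau_n\}$ and $\Pi=\Pi_*$ on its complement. By (\ref{gram}), both $\|\hat V\|_F^2/n$ and its inverse are $O_p(1)$. Condition (ii) holds by construction. On the first event, (i) and (iii) hold as in Theorem \ref{thm:ols}. For the complement, let $Z$ be any feasible solution of (\ref{kkt}), and put $\Xi=\Pi_*V$ and $\Delta=\Delta(Z)$.

\emph{Condition (iii).} Premultiplying (\ref{kkt}) by $Z'$ gives
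\[
Z'X=Z'\hat V=Z'Z+\mu\sum_k(Z'B_kZ)^2 .
\]
This matrix is symmetric and dominates $Z'Z$. Taking traces yields $\|Z\|_F^2+\mu\Delta^2\le\|Z\|_F\|\hat V\|_F$. Hence $\|Z\|_F\le\|\hat V\|_F$ and $\mu\Delta^2\le\|\hat V\|_F^2/4$. Since $\mu>0$ forces $\Delta=\tau_n$,
\begin{equation}\label{mult}
\mu\Delta\le1/(4\varepsilon_n).
\end{equation}
Let $\omega^2=\sum_k\|\Xi'B_kZ\|_F^2$. Lemma \ref{lem:proj}(c) gives $\omega=O_p(n^{7/8})=o_p(\tau_n)$. Since $\Xi'\cD(Z)=\sum_k(\Xi'B_kZ)(Z'B_kZ)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\|\Xi'\cD(Z)\|_F\le\omega\Delta,\qquad|\langle\Xi,\cD(Z)\rangle|\le\omega\Delta .
\end{equation}
Premultiplying (\ref{kkt}) by $\Xi'$ and using (\ref{mult}) and (\ref{cs}), we obtain
\[
\Xi'Z=\Xi'\Xi+\Xi'\tilde Q-\mu\,\Xi'\cD(Z)=\Xi'\Xi+O_p(\sqrt n)+O_p(n^{7/8}/\varepsilon_n)=\Xi'\Xi+o_p(n).
\]
By Lemma \ref{lem:proj}(a), it follows that
$Z'Z\succeq Z'\Xi(\Xi'\Xi)^{-1}\Xi'Z=\tilde V'\tilde V+o_p(n)$.

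\emph{Condition (i).} By (\ref{kkt}), $H=Z-\Xi$ equals $\Pi_*\tilde Q-\mu\Pi_*\cD(Z)$. Using $\langle Z,\cD(Z)\rangle=\Delta^2$ and (\ref{cs}),
\[
\|H\|_F^2=\langle H,\tilde Q\rangle-\mu\langle Z-\Xi,\cD(Z)\rangle\le\|H\|_F\|\tilde Q\|_F-\mu\Delta(\Delta-\omega).
\]
Either $\mu=0$ or $\Delta=\tau_n$, and $\tau_n\ge\omega$ with probability approaching one. In both cases we conclude that $\|H\|_F\le\|\tilde Q\|_F$.

\emph{Condition (iv).} On the event $\{\Delta(\hat V)>\tau_n\}$, Lemma \ref{lem:proj}(b) gives $\varepsilon_n\sqrt n\lesssim1+\|\tilde Q\|_F$. Multiplying by $\|r\|$ and using (\ref{approx}), we find that on this event $\|r\|^2=o_p(\varepsilon_n^{-2})=o_p(n^{1/4})$.

Lemma \ref{lem:master} now gives (a). For (b), write $\Gamma=\Gamma(Z_*)$. By (iii),
\[
\Omega(Z_*)\preceq\|\Psi\|\,\Gamma^{-1}(Z_*'Z_*/n)\Gamma^{-1}\preceq\|\Psi\|\,\Gamma^{-1}\preceq\|\Psi\|\,(\tilde V'\tilde V/n)^{-1}+o_p(1).
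\]
For (c), condition (i) and Lemma \ref{lem:proj}(a) give $\|Z_*-\hat V\|_F\le2\|\tilde Q\|_F+O_p(n^{1/4})=o_p(\sqrt n)$. Hence $\Gamma(Z_*)-\Gamma(\hat V)=o_p(1)$ and $(Z_*-\hat V)'U=o_p(\sqrt n)$. The claim follows from the expansion in Step 1 of Lemma \ref{lem:master}, applied to both estimators. \qed

\subsection{Proof of Theorem \ref{thm:ridge}}

We use the following facts: $\tr D=\nu$; $\|M\diag(a)M\|_F^2=a'Ga$; and $0\preceq G\preceq I\odot M=D$, by Schur's product theorem. In addition,
\[
0\prec\lambda\kappa\preceq D^{-1},\qquad\kappa G\kappa\preceq\kappa,\qquad G\kappa G\preceq G .
\]

\emph{Step 1: normality.} Lemma \ref{lem:qf} and $\|M\|_F^2=\nu$ give $\Gamma_\nu=\E[\tilde V'\tilde V|\cW]/\nu+o_p(1)$. So $\Gamma_\nu$, $\Sigma_\nu$ and their inverses are $O_p(1)$. The $i$th row of $\tilde V$ has conditional fourth moment $\lesssim M_{ii}^2$. Hence $\sum_i\|\hat v_i\|^4\lesssim\nu+\|\tilde Q\|_F^4\lesssim\nu$. Also, $\hat V'R=\hat V'MR=o_p(\sqrt\nu)$. As in Lemma \ref{lem:master}, Lyapunov's theorem gives the limit law with $\Sigma_\nu$ in place of $\hat\Sigma^{\mathtt R}$. In particular, $\hat\beta(\hat V)-\beta=O_p(\nu^{-1/2})$.

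By polarization, it remains to show that $\nu\,t'(\hat\Sigma^{\mathtt R}-\Sigma_\nu)t=O_p(\nu^{2/3})$ for fixed $t\in\mathbb R^d$. Put $\eta=Vt$, $\xi=M\eta$, $q=\tilde Qt$ and $v=\xi+q$. Let $\psi$ be the diagonal of $\Psi$, and define the norm $|g|_\kappa=(g'\kappa g)^{1/2}$.

\emph{Step 2: noise.} With $a=\kappa q^2$, we have $|q^2|_\kappa^2=q'M\diag(a)Mq\le\|q\|^2(a'Ga)^{1/2}\le\|q\|^2|q^2|_\kappa$. Also $|q\odot\xi|_\kappa^2\le\lambda^{-1}\sum_iq_i^2\xi_i^2/M_{ii}$, and $\E[\xi_i^2|\cW]\lesssim M_{ii}$. Therefore
\begin{equation}\label{qpart}
|q^2|_\kappa+|q\odot\xi|_\kappa\lesssim\|q\|^2+\|q\|/\sqrt\lambda\lesssim\nu^{1/3}.
\end{equation}
Given $\cW$, the vector $\xi^2$ has mean $Gs$, where $s=\E[\eta^2|\cW]$. By Lemma \ref{lem:qf}, its covariance matrix is $\preceq O_p(1)G$. Hence
\[
\E[|\xi^2|_\kappa^2|\cW]\lesssim s'Gs+\tr(\kappa G)\lesssim\nu+\tr(D^{-1}G)/\lambda=\nu+\nu/\lambda .
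\]
It follows that $A=M\diag(\kappa v^2)M$ satisfies $\|A\|_F\le|v^2|_\kappa\lesssim\nu^{2/3}$.

Now $\nu\,t'\hat\Sigma^{\mathtt R}t=(U+e)'A(U+e)$, where $e=MR-\hat V(\hat\beta(\hat V)-\beta)$ and $\|e\|=O_p(1)$. As in Step 3 of Lemma \ref{lem:master}, the terms involving $e$ are $O_p(\|A\|_F)$. By Lemma \ref{lem:qf}, $U'AU=\psi'G\kappa v^2+O_p(\|A\|_F)$. Since $\nu\,t'\Sigma_\nu t=\psi'v^2$, it suffices to prove
\begin{equation}\label{bias}
\psi'\Lambda v^2=O_p(\nu^{2/3}),\qquad\Lambda=I-G\kappa=\lambda D\kappa .
\end{equation}

\emph{Step 3: bias.} For any $g$, the Cauchy--Schwarz inequality gives
$|\psi'\Lambda g|\le(\lambda\psi'D\psi)^{1/2}|g|_\kappa\lesssim\nu^{1/3}|g|_\kappa$.
In view of (\ref{qpart}), only $\psi'\Lambda\xi^2$ remains. Write
\[
\psi'\Lambda\xi^2=\sum_{i,j,k}(F_i)_{jk}\,\psi_i\eta_j\eta_k,\qquad F_i=M\diag(\Lambda_{i1},\dots,\Lambda_{in})M .
\]
The matrix $\Lambda G=\lambda D-\lambda^2D\kappa D$ is symmetric, and
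\begin{equation}\label{Lam}
0\preceq\Lambda G\preceq\lambda D,\qquad\Lambda G\Lambda'\preceq\lambda D,\qquad\sum_i\|F_i\|_F^2=\tr(\Lambda G\Lambda')\le\lambda\nu .
\end{equation}
Since $(F_i)_{jj}=(\Lambda G)_{ij}$, the terms with $j=k$ sum to $\psi'\Lambda G\eta^2$. By (\ref{Lam}), this is at most $\lambda(\psi'D\psi)^{1/2}((\eta^2)'D\eta^2)^{1/2}\lesssim\lambda\nu$ in absolute value.

For the terms with $j\ne k$, note that by Assumption \ref{a1}, $\psi_i$ is a function of $V_i$ and $\cW$. Because $\max_i\psi_i=O_p(1)$, it is enough to prove the bound with each $\psi_i$ truncated at an arbitrary fixed constant. Given $\cW$, the pairs $(\psi_i,\eta_i)$ are then independent and the $\psi_i$ are bounded. Write $\psi_i=\bar\psi_i+\tilde\psi_i$ with $\bar\psi_i=\E[\psi_i|\cW]$, and put $c_i=\E[\tilde\psi_i\eta_i|\cW]$. The terms with $j\neq k$ split into four sums, each centered given $\cW$:
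\begin{align*}
S_1&=\sum_{j\ne k}\Big(\sum_i\bar\psi_iF_i\Big)_{jk}\eta_j\eta_k,&
S_2&=\sum_{i,j,k\text{ distinct}}(F_i)_{jk}\tilde\psi_i\eta_j\eta_k,\\
S_3&=2\sum_{i\ne k}(F_i)_{ik}(\tilde\psi_i\eta_i-c_i)\eta_k,&
S_4&=2\sum_k\eta_k\sum_{i\ne k}c_i(F_i)_{ik}.
\end{align*}
In $S_1$, $S_2$ and $S_3$, each summand is a multiple of a product of independent centered factors. Summands with different index sets are therefore uncorrelated, and each index set occurs at most six times. By (\ref{Lam}), the conditional variance of $S_1$ is $\lesssim\bar\psi'\Lambda G\Lambda'\bar\psi\lesssim\lambda\nu$. Those of $S_2$ and $S_3$ are $\lesssim\sum_i\|F_i\|_F^2\le\lambda\nu$.

For $S_4$, we compute
\[
\sum_{i\ne k}c_i(F_i)_{ik}=\big[M(\lambda\kappa\odot M)Dc\big]_k-c_k(\Lambda G)_{kk}.
\]
Schur's theorem gives $0\preceq\lambda\kappa\odot M\preceq D^{-1}\odot M=I$, and (\ref{Lam}) gives $0\le(\Lambda G)_{kk}\le\lambda M_{kk}$. The conditional variance of $S_4$ is thus $\lesssim\|Dc\|^2\lesssim\nu$. Altogether, $\psi'\Lambda\xi^2=O_p(\lambda\nu+\sqrt\nu)$, which proves (\ref{bias}). \qed

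\subsection{Proof of Theorem \ref{thm:rate}}

Let $\Phi$ be block diagonal with $b^2$ identical blocks. Each block has the $2b^2$ rows $(e_j',\pm e_k')/\sqrt{2b}$, $1\le j,k\le b$, where the $e_j$ are the unit vectors of $\mathbb R^b$. Then $\Phi$ is $n\times\nu$ and $\Phi'\Phi=I$. Choose $W$ of full column rank with $M=\Phi\Phi'$. The family $\mathfrak P_n$ consists of the models
\[
X=W\delta+V,\qquad y=W\gamma+U,
\]
where $\delta$ and $\gamma$ are arbitrary, and all $V_i$ and $U_i$ are independent $\mathcal N(0,s_i)$ with $s_i\in[1/2,3/2]$. Assumption \ref{a4} holds. By Lemma \ref{lem:qf}, uniformly over the family,
\[
\Sigma_\nu=\|\Phi'\diag(s)\Phi\|_F^2/\nu+O_p(\nu^{-1/2}).
\]

Under hypothesis 0, let $s_i=1$ for all $i$. Under hypothesis 1, draw for each block an independent $b\times b$ matrix $S$ of i.i.d.\ uniform signs, and give row $(j,k,\pm)$ the variance $1\pm S_{jk}/2$. The corresponding block of $\Phi'\diag(s)\Phi$ is
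\[
I+\Theta_S,\qquad\Theta_S=\frac1{2b}\begin{pmatrix}0&S\\S'&0\end{pmatrix},\qquad\|\Theta_S\|\le\frac12,\qquad\|\Theta_S\|_F^2=\frac12 .
\]
Up to $O_p(\nu^{-1/2})$, the target therefore equals $1$ under hypothesis 0 and $1+1/(4b)$ under hypothesis 1. The gap exceeds $0.3\,\nu^{-1/3}$.

Under both hypotheses, draw $W\delta$ and $W\gamma$ independently from $\mathcal N(0,h(I-M))$. Fix $n$ and let $h\to\infty$. The joint law of the data then approaches, in total variation, one in which $((I-M)X,(I-M)y)$ is independent of $(\Phi'X,\Phi'y)$ and has the same distribution under both hypotheses. This is because the distance between $\mathcal N(a,hI)$ and $\mathcal N(0,hI)$ tends to zero for each $a$. It thus suffices to show that the total variation distance between the two laws of $(\Phi'X,\Phi'y)$ stays bounded away from one.

Let $L$ be the likelihood ratio of these two laws. The blocks are independent, and given $S$ each contributes two independent $\mathcal N(0,I+\Theta_S)$ vectors. With $\tilde S$ an independent copy of $S$, Gaussian integration gives
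\[
\E_0L^2=\big\{\E\det(I-\Theta_S\Theta_{\tilde S})^{-1}\big\}^{b^2}=\big\{\E\det(I-F)^{-2}\big\}^{b^2},\qquad F=\frac{S\tilde S'}{4b^2}.
\]
Here $\|F\|_F\le1/4$, $|\tr F|\le1/4$, and $|\tr F^k|\le\|F\|_F^k$ for $k\ge2$. In the series $\log\det(I-F)^{-2}=2\sum_{k\ge1}\tr F^k/k$, the even powers sum to $\ell_0=\tr F^2+O(\|F\|_F^4)$, and the odd powers sum to $\ell_1=2\tr F+O(\|F\|_F^3)$. Since $F$ and $-F$ have the same law, for an absolute constant $C$,
\[
\E\det(I-F)^{-2}=\E[e^{\ell_0}\cosh\ell_1]\le1+\E\tr F^2+C\,\E\big[(\tr F)^2+\|F\|_F^4\big].
\]
Direct calculation gives $\E\tr F^2=\E(\tr F)^2=1/(16b^2)$. Each entry of $S\tilde S'$ is a sum of $b$ independent signs, so $\E\|F\|_F^4\le b^2\sum_{j,k}\E F_{jk}^4\le3/(256b^2)$. Hence $\E_0L^2\le C'$ for an absolute constant $C'$.

By the Cauchy--Schwarz and H\"older inequalities,
\[
\E_0\min(1,L)\ge\tfrac12(\E_0\sqrt L)^2\ge\frac1{2\,\E_0L^2}\ge\frac1{2C'} .
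\]
The two error probabilities of the test that compares $\tilde\Sigma_n$ with $1+1/(8b)$ therefore sum to at least $1/(2C')-o(1)$. Outside an event of probability $o(1)$, an error implies $|\tilde\Sigma_n-\Sigma_\nu|>\nu^{-1/3}/10$. The theorem follows with $c=1/(4C')$. \qed

\end{document}
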